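\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ld}{\lambda}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{thA}{Theorem A (almost every scaling)}
\newtheorem*{thB}{Theorem B (every map)}
\newtheorem*{thC}{Theorem C (tree lemma)}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exm}{Example}[section]

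\title{Interior Points in Images of Products of Conformal Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a product of conformal regular Cantor sets and $h$ a map into $\R^l$, with $HD(K)>l$. The dimension formula of Moreira and Zamudio gives $HD(h(K))=l$. We prove that $h(K)$ has interior points after almost every rescaling of the factors, when $h$ is linear and transversal and $l$ is at most half the ambient dimension. Affine Cantor sets are included. In particular, if $K_1,K_2\subset\R$ are self-similar and their dimensions add up to more than one, then $K_1+tK_2$ contains an interval for almost every $t$. For nonlinear Cantor sets and each individual transversal $h$, real valued or holomorphic, we obtain positive measure, and interior points under an explicit further condition.
\end{abstract}

\section{Introduction.}

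Let $\F$ be $\C$ or $\R$, and let $K_1,\dots,K_n\subset\F$ be conformal regular Cantor sets of class $C^2$. Write
\[K=K_1\times\dots\times K_n,\quad d_j=HD(K_j),\quad d=d_1+\dots+d_n,\quad N=\dim_\R\F^n.\]
For $\F=\C$, Moreira and Zamudio \cite{MZ} proved that
\[HD(h(K))=\min\{l,d\}\]
for $C^1$ maps $h$ into $\R^l$, under three hypotheses. The first is that no $K_j$ is essentially affine. The second is that $Dh$ is transversal at some point of $K$. Here an $\R$-linear map $B:\F^n\to\R^l$ is \emph{transversal} if its restriction to every coordinate subspace $\F^I$, $I\subset\{1,\dots,n\}$, is injective or onto. For the third, let $\G$ be $(\C^*)^n$ if $\F=\C$ and $(0,\infty)^n$ if $\F=\R$, acting on $\F^n$ coordinatewise.
\begin{itemize}
\item[(D)] There are periodic points $o_j\in K_j$, with multipliers $1/\alpha_j$, such that the elements $(1,\dots,\alpha_j,\dots,1)$ and $(s,\dots,s)$, $s>0$, generate a dense subgroup of $\G$.
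\end{itemize}

When $d>l$, the formula says that $h(K)$ has full dimension. The question behind it, going back to Palis \cite{PT}, is whether $h(K)$ has interior points. We answer this question in several cases. Call $K_j$ \emph{nonlinear} if it is not essentially affine and, when $\F=\C$, not essentially real. The hypotheses of \cite{MZ} imply that every $K_j$ is nonlinear.

\begin{thA}
Let $B:\F^n\to\R^l$ be transversal, with $l<d$ and $2l\le N$. Assume one of the following:
\begin{itemize}
\item[(i)] all the $K_j$ are nonlinear;
\item[(ii)] all the $K_j$ are affine, and either (D) holds or $N=2$.
\end{itemize}
Then $B(\ld K)$ has nonempty interior for almost every $\ld\in\G$.
\end{thA}

For instance, any two nonlinear Cantor sets in $\C$ with $d_1+d_2>2$ satisfy $int(K_1+tK_2)\ne\emptyset$ for almost every $t\in\C$. In case (ii) we cannot replace ``almost every'' by ``every'', see Example \ref{ex:lattice}.

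The next theorem has no exceptional parameters. Call $h$ \emph{scalar} if $l=1$, or if $\F=\C$ and $h$ is holomorphic with values in $\C=\R^2$. The \emph{distortion dimension} $d_j^*$ of $K_j$ (Definition \ref{def:dstar}) measures how spread out the second derivatives of its limit geometries are. It is positive whenever $K_j$ is nonlinear.

\begin{thB}
Let all the $K_j$ be nonlinear, and let $l<d$. Let $h$ be a scalar $C^2$ map from a neighborhood of $K$ into $\R^l$, with $Dh(x_0)$ transversal at some $x_0\in K$.
\begin{itemize}
\item[(a)] The set $h(K)$ has positive Lebesgue measure.
\item[(b)] If $2l<N$ and $d_1^*+\dots+d_n^*>l$, then $h(K)$ has nonempty interior.
\end{itemize}
\end{thB}

Hypothesis (D) is not needed in Theorem B. We record two consequences.

\begin{cor}\label{cor:ss}
If $K_1,K_2\subset\R$ are self-similar sets with $HD(K_1)+HD(K_2)>1$, then $K_1+tK_2$ contains an interval for almost every $t\in\R$. If $E\subset\R^2$ is self-similar and $HD(E)>1$, then almost every orthogonal projection of $E$ contains an interval.
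\end{cor}

\begin{cor}\label{cor:cf}
Let $n\ge3$, and let $K_j$ be the set of continued fractions with digits in a finite set $A_j$ of at least two positive integers. If $d>1$, then $t_1K_1+\dots+t_nK_n$ contains an interval for all nonzero $t_1,\dots,t_n$. The same sum has nonempty interior in $\C$ if the digits are Gaussian integers of modulus at least $3$, no $K_j$ is essentially real, and $d>2$.
\end{cor}

The thresholds cannot be lowered, since $h(K)$ is a null set when $d<l$. Corollary \ref{cor:ss} proves the conjecture of Palis for affine Cantor sets when ``generic'' means ``for almost every relative scale''.

We now compare with earlier work. Moreira and Yoccoz \cite{MY} obtained intervals in $K_1-K_2$ for an open and dense set of pairs with $d>1$. Ara\'ujo, Moreira and Zamudio \cite{AMZ} proved the complex analogue. Their proofs perturb the dynamics, and do not apply within the affine class or to a given pair. Takahashi \cite{T1,T2} created intervals in sums and projections of self-similar sets by perturbations with more freedom than the affine conjecture allows.

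For a given system, the best previous conclusion that we know in the whole range $d>l$ is positive measure. Marstrand's theorem gives it for almost every direction. For the sets in Corollary \ref{cor:ss}, Shmerkin and Solomyak \cite{SS} showed that the exceptions have dimension zero, and Jin and Sahlsten \cite{JS} removed them under Diophantine conditions and a stronger dimension bound. Algom, Rodriguez Hertz and Wang \cite{ARW} proved absolute continuity for every convolution of two self-conformal measures on $\R$ with dimension sum above one, one of them nonlinear. They also treated every line projection of a nonlinear holomorphic self-conformal measure of dimension above one. Thus the cases of Theorem B(a) with $N=2$ and $h$ linear are essentially due to them, by a different method.

The strongest statement one could hope for is that $h(K)$ has interior points for all nonlinear $K_j$ and all transversal $C^1$ maps with $l<d$. We do not prove this. Theorem A leaves out $2l>N$. Theorem B(b) requires a scalar $C^2$ map and a condition on the $d_j^*$, and it does not cover a prescribed sum of two sets. We also say nothing about open and dense sets of affine pairs.

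The idea of the proof is as follows. If the image of a measure has dense holes, then its smoothed density has \emph{ridges} at arbitrarily small scales. By a martingale argument, a ridge is visible in most cylinders along the corresponding fiber. Two such fibers through one point cannot drift slowly apart, since the ridge would then be in two places at once. This determines the direction and the curvature of the fiber digit by digit, and leaves too few possibilities.

The digit by digit count is in the spirit of the Erd\H{o}s--Kahane argument \cite{PSS}, and the comparison of two fibers is inspired by Ratner's shearing argument \cite{Rat}. Trees with good projections at every scale come from \cite{MY,PS,HS,MZ}. The passage from hyperplanes to polynomials follows an idea of \cite{KLW}.

Section 2 contains the definitions and the statement of a tree lemma. Section 3 deduces Theorems A and B from it. Section 4 proves the tree lemma.

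\subsection{Notation}

\begin{itemize}
\item Products, quotients and squares of vectors in $\F^n$ are taken coordinatewise. A dot denotes the real inner product.
\item On $\G$ we use Haar measure and the invariant metric given by logarithmic coordinates.
\item $V_r(X)$ is the $r$-neighborhood of $X$, and $a\approx b$ means that $a/b$ is bounded above and below by positive constants.
\item $U:=\ker B$. Constants implied by $O(\cdot)$ \emph{in an exponent} depend only on $K$ and $B$.
\end{itemize}

\section{Basic Definitions}

\subsection{Conformal Regular Cantor Sets}

We use the definitions of \cite[Section 2]{MZ}, and those of \cite{PT} when $\F=\R$. Thus $K_j$ is the maximal invariant set of a mixing, expanding, $C^2$ Markov map on finitely many disjoint pieces, which are labeled by letters. At points of $K_j$ its derivative is multiplication by an element of $\C^*$, or of $(0,\infty)$ if $\F=\R$. The set is \emph{affine} if the map is $\F$-affine on each piece.

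An admissible word $w$ determines an inverse branch $f_w$, defined on the piece of its last letter, and a cylinder $K_j(w)$ of diameter $r_w$. If $v$ ends with the first letter of $w$, the word $vw$ is defined by $f_{vw}=f_v\circ f_w$. A \emph{past} is an admissible sequence $\theta=(\dots,\theta_{-1},\theta_0)$.

We use the following standard facts. One has $|f_w'|\approx r_w$, and disjoint cylinders are at distance at least a constant times the smaller diameter. There are $O(r^{-d_j})$ words with $r_w\ge r$. The set $K_j$ carries a \emph{natural measure}, giving mass $\approx r_w^{d_j}$ to $K_j(w)$. The corresponding Gibbs measure $\mathfrak m_j$ on pasts gives mass $\approx r_w^{d_j}$ to the pasts ending in $w$.

For each $j$ fix a periodic point $o_j$, taking the one in (D) when (D) is assumed. Let $a_j$ be its first letter. A \emph{loop} is a word that starts and ends with $a_j$. Let $\pi_j$ be the loop fixing $o_j$, and $\alpha_j=f_{\pi_j}'(o_j)$. For a tuple of words $u=(u_1,\dots,u_n)$ we write $K(u)=\prod K_j(u_j)$ and $f_u=\prod f_{u_j}$, so that $f_u'(x)\in\G$. The tuples $o,a,\pi,\alpha$ are defined in the same way.

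\subsection{Limit Geometry}

By \cite[Theorem 2.1]{MZ}, the branches along a past $\theta$, normalized by affine maps, converge in $C^2$ to a \emph{limit geometry} $k^\theta$. The convergence is uniform in $\theta$, so the normalized branches form a precompact family in $C^2$. A complex Cantor set is \emph{essentially real} if its image under a limit geometry lies in a line. If it is not, then it has two independent tangent directions at each of its points, and the second derivatives of the branches at those points are $\C$-bilinear \cite[Section 2.4]{MZ}.

For nonlinear or affine $K_j$ we can therefore define $\NN_w(x):=f_w''(x)/f_w'(x)\in\F$ for $x\in K_j$. These functions are uniformly bounded, and
\begin{equation}\label{eq:chain}
\NN_{vw}(x)=\NN_w(x)+f_w'(x)\,\NN_v(f_wx).
\end{equation}
Uniformly in $w$ and in $x,y\in K_j$, as $y-x\to0$,
\begin{equation}\label{eq:taylor}
\begin{split}
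\frac{f_w(y)-f_w(x)}{f_w'(x)}&=(y-x)+\tfrac12\NN_w(x)(y-x)^2+o(|y-x|^2),\\
\frac{f_w'(y)}{f_w'(x)}&=1+\NN_w(x)(y-x)+o(|y-x|).
\end{split}
\end{equation}
Along a past, $\NN_w$ converges to $\NN_\theta=(k^\theta)''/(k^\theta)'$. The set $K_j$ is \emph{essentially affine} if $\NN_\theta$ depends only on $\theta_0$. This is equivalent to the definition in \cite{MZ}.

\begin{defn}\label{def:dstar}
The \emph{distortion dimension} $d_j^*$ is the supremum of the $\kappa\ge0$ for which there is $C$ such that
\begin{equation}\label{eq:frost}
\mathfrak m_j\{\theta:\ \theta_0=a,\ \dist(\NN_\theta(x),L)\le r\}\le Cr^\kappa
\end{equation}
for every letter $a$, every $x\in K_j(a)$, every $r>0$ and every one-point set $L\subset\F$.
\end{defn}

The next lemma is proved in Section \ref{sec:spread}.

\begin{lem}\label{lem:spread}
If $K_j$ is nonlinear, then (\ref{eq:frost}) holds with some $\kappa>0$, uniformly over all real affine hyperplanes $L\subset\F$.
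\end{lem}

Suppose that (\ref{eq:frost}) holds for $L$ and that $r$ is small. Then
\begin{equation}\label{eq:words}
\#\{v:\ r^{1+\ve}\le r_v\le r^{1-\ve},\ \dist(\NN_v(x),L)\le r^{1-\ve}\}\le r^{\kappa-d_j-O(\ve)}.
\end{equation}
Indeed, the pasts ending in such a word $v$ have mass at least $r^{d_j+O(\ve)}$, and they satisfy $\dist(\NN_\theta(x),L)=O(r^{1-\ve})$. Each past ends in $O(\log(1/r))$ of these words.

\subsection{Transversality}

In this subsection $B$ is transversal and $l<N$. The first lemma is a variant of \cite[Proposition 3.1]{MZ}.

\begin{lem}\label{lem:trans}
For compact $\Lambda_1\subset\G$ and $y\ne0$, the set $\{\ld\in\Lambda_1:|B\ld y|\le r\}$ has measure $O((r/|y|)^l)$.
\end{lem}
\begin{proof}
Assume $|y|=1$, and let $I=\{j:|y_j|\ge c\}$ for a small constant $c$. If $B$ is injective on $\F^I$, then $|B\ld y|$ is bounded below. Otherwise $B$ maps $\F^I$ onto $\R^l$. In that case fix the other coordinates of $\ld$, and note that $(\ld_jy_j)_{j\in I}$ has bounded density and bounded support.
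\end{proof}

\begin{lem}\label{lem:lin}
Let $2l\le N$ and $0\neq Y\in\R^l$. For $y\in\F^n$ let $Q_y$ be the quadratic form $x\mapsto Y\cdot B(yx^2)$ on $U$.
\begin{itemize}
\item[(a)] The space $\{\xi\in\F^n:Y\cdot B(\xi x)=0\text{ for all }x\in U\}$ has real dimension $l$.
\item[(b)] There is $j$ such that $y\mapsto Q_y$ is not zero on $\F^{\{j\}}$.
\item[(c)] If $B$ is scalar and $2l<N$, then $y\mapsto Q_y$ is injective.
\end{itemize}
\end{lem}
\begin{proof}
(a) Suppose that $x\in U$ satisfies $Y\cdot B(\xi x)=0$ for all $\xi$, and let $I=\{j:x_j\ne0\}$. Then $B|_{\F^I}$ is not onto, so it is injective and $x=0$. Hence $\xi\mapsto Y\cdot B(\xi\,\cdot)$ maps onto $U^*$, which has dimension $N-l$.

(b) Choose $j$ with $Y\cdot B\neq0$ on $\F^{\{j\}}$. It suffices to find $x\in U$ with $x_j\ne0$. This is clear if $n=1$. If $n\ge2$, the other coordinates span a space of dimension at least $N/2\ge l$, which $B$ maps onto $\R^l$.

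(c) After a diagonal change of variables, either $Bx=\sum x_j$ and $n\ge3$, or $\F=\C$, $Bx=\re\sum x_j$ and $n\ge2$. Let $Q_y=0$, and let $e_j$ be the standard basis. Testing on the $\F$-multiples of $e_j-e_k$ gives $y_j+y_k=0$ for $j\neq k$. This settles $n\ge3$. In the remaining case, testing on $ie_1$ and $(1+i)e_1-e_2$ gives $y_1=y_2=0$.
\end{proof}

By compactness, all three statements hold with bounds that are uniform over unit vectors $Y$.

\subsection{Tree Lemma}

A \emph{tree} is a family of tuples of words ending in $a$, called \emph{nodes}. They are arranged in levels $i\ge i_0$, with a single node, the root, at level $i_0$. Each node $u$ has the same number $M$ of children $ue$. The \emph{edges} $e$ are tuples of loops, and the sets $K(ue)$ are pairwise disjoint. We say that a set meets $u$ if it meets $K(u)$. Put $z_u:=f_u(o)$, and let $\mu$ be the probability measure that gives equal mass to the nodes of each level.

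Fix $\Delta>0$ and $\Lambda\subset\G$. A \emph{thin set} of a node $u$ of level $i$ is a set
\[\big\{z:\ \Delta^{-i}\ld(z-z_0)\in V_{\Delta^2}(\{x\in U:|p(x)|\le\Delta^2\})\big\},\]
where $\ld\in\Lambda$, $z_0\in K(u)$, and $p$ is a real polynomial on $U$ of degree at most two with $|\nabla p(0)|+\|D^2p\|=1$.

\begin{thC}
Let $B$ be transversal and $l<d$. Suppose that the $K_j$ are all nonlinear, or all affine and satisfy (D). There is $\kappa_0>0$ such that, for every small $\ve>0$ and every $\Delta_0>0$, there are $\Delta<\Delta_0$ and a neighborhood $\Lambda$ of $1\in\G$ with the following property. Every cylinder of $K$ contains the root of a tree with $M\ge\Delta^{-d+\ve}$ in which each node $u$, of level $i$, satisfies:
\begin{itemize}
\item[(T1)] $\Delta^{i+\ve}\le|f_{u_j}'|\le\Delta^{i-\ve}$ for all $j$, and $\diam K(u)\le\Delta^{i-\ve}$.
\item[(T2)] For $\ld\in\Lambda$ and $t\in\R^l$, the tube $\{z:|B\ld z-t|\le\Delta^{i+1}\}$ meets at most $\Delta^{l-\ve}M$ children of $u$.
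\item[(T3)] Each thin set of $u$ meets at most $\Delta^{l+\kappa_0}M$ children of $u$.
\item[(T4)] The node $u$ has a \emph{type}, and the number of types at level $i$ is bounded by a polynomial in $i$. Nodes of the same level and type have the same edges. The type of $ue$ is determined by $e$ and the type of $u$.
\end{itemize}
Suppose instead that $N=2$ and all the $K_j$ are generated by homotheties with one common positive ratio. Then for each compact $\Lambda_1\subset\G$ such a tree exists for $\ld K$, for all $\ld\in\Lambda_1$ outside a set of measure $O(\ve)$.
\end{thC}

\section{Interior Points}

We treat the two theorems together, using a group $T\subset\G$ and a family of maps $h_\tau$, $\tau\in T$.
\begin{itemize}
\item For Theorem A, let $T=\G$, $h_\tau=B\tau$ and $\ld(z)=1$.
\item For Theorem B, let $B=Dh(x_0)$. Let $T$ consist of the elements $\tau=(s,\dots,s)$, with $s>0$ if $l=1$ and $s\in\C^*$ if $l=2$, and let $h_\tau=sh$. Since $h$ is scalar, $Dh(z)=B\ld(z)$ near $x_0$, where $\ld(z)\in\G$ is continuous and $\ld(x_0)=1$. Note that $\dim T=l$, and that $l<d$ forces $2l\le N$.
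\end{itemize}
In both cases $Dh_\tau(z)=B\tau\ld(z)$. Fix a small $\ve$ and put $\beta=\sqrt\ve$. Take a tree from Theorem C, with $\Delta$ so small that powers of $\log(1/\Delta)$ and constants depending only on $K$ and $B$ are absorbed by $\Delta^{-\ve}$. Choose its root, and a small compact neighborhood $T_0$ of $1$ in $T$, so that $\tau\ld(z)\in\Lambda$ for $\tau\in T_0$ and $z$ in the root. Put $\nu_\tau=(h_\tau)_*\mu$.

\subsection{Ridges}

Let $\varphi(t)=\exp(-\sqrt{1+|t|^2})$ on $\R^l$. Every derivative of $\varphi$ is bounded by a multiple of $\varphi$. For a compactly supported probability measure $\nu$ on $\R^l$, put
\[g_\rho(t)=\int\varphi\Big(\frac{y-t}{\rho}\Big)\,d\nu(y),\qquad\rho\in2^{\Z}.\]
The pair $(t,\rho)$ is a \emph{$b$-ridge} of $\nu$ if
\[g_\rho(t)\ge\rho^{l+\ve}\quad\text{and}\quad\rho^2\partial_e^2g_\rho(t)\le-b\,g_\rho(t)\ \text{ for some unit vector }e.\]

\begin{lem}\label{lem:ridge}
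There are $b,R>0$ and a neighborhood $S$ of the identity in $GL_l(\R)$, depending only on $\ve$ and $l$, with the following property. Let $t_0\notin\supp\nu$, let $\rho_0$ maximize $\rho^{-l-\ve}g_\rho(t_0)$, and suppose that the maximum is at least $1/b$. Then there are $\rho\in\{\rho_0,\rho_0/2\}$ and $t\in V_{R\rho_0}(t_0)$ such that $(At,\rho)$ is a $b$-ridge of $A_*\nu$ for every $A\in S$.

If $\supp\nu$ has empty interior, such pairs $(t,\rho)$ exist with $\rho$ arbitrarily small.
\end{lem}
\begin{proof}
The maximum exists because $\rho^{-l-\ve}g_\rho(t_0)$ tends to zero as $\rho\to0$ and as $\rho\to\infty$. Suppose that the statement fails for $b=1/k$, $R=k$ and the $1/k$-neighborhood of the identity, for every $k$. Translate, dilate and multiply the $k$-th counterexample by a constant, so that $t_0=0$, $\rho_0=1$ and $g_1(0)=1$. Then $g_\rho(0)\le\rho^{l+\ve}$ for all $\rho\in2^\Z$, so balls of radius $r\ge1$ about $0$ have mass $O(r^{l+\ve})$. A subsequence converges vaguely to a measure $\nu_\infty$, and the functions $g_\rho$ converge with their derivatives.

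Suppose that $g_1$ or $g_{1/2}$ is not convex for $\nu_\infty$. Then some second directional derivative is negative at some point $t$. This persists for large $k$ and $A$ near the identity. In the original normalization the value of $g_\rho$ there is at least a constant times $k\rho_0^{l+\ve}$. We obtain the required ridges, a contradiction.

So both functions are convex and nonnegative, and their integrals over $V_r(0)$ are $O(r^{l+\ve})$. Since $\ve<1$, both are constant, and $g_1\equiv1$. Computing $\nu_\infty*\varphi*\varphi(2\,\cdot)$ in two ways gives $g_{1/2}\equiv2^{-l}$. This contradicts $g_{1/2}(0)\le2^{-l-\ve}$.

For the last assertion, take $r\in2^\Z$ small. Some ball of radius $r$ has mass at least $c_1r^l$, and it contains a point $t_0\notin\supp\nu$. The maximum at $t_0$ is at least $c_2r^{-\ve}$. Since $g_\rho\le1$, the maximizing scale tends to zero with $r$.
\end{proof}

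From now on $b$ is fixed and we speak simply of ridges. For Theorem B we shrink $T_0$ so that it lies in $S$.

\subsection{Marked Nodes}

Let $c=\Delta^{k_0}$ be a small constant, to be fixed in Section \ref{sec:count}. Outside exponents, the constants in $O(\cdot)$ may now depend on $\ve$ and on the tree, but not on $c$ or $\rho$. The scale $\rho$ is small in terms of all these data, and $o(1)$ refers to $\rho\to0$. Define $m$ by $\Delta^{m+1}<\rho\le\Delta^m$.

Given a ridge $(t,\rho)$ of $\nu_\tau$, put
\[\ell=\frac{h_\tau-t}{\rho},\qquad \Pp=\frac{\varphi(\ell)\,\mu}{g_\rho(t)},\qquad
\Xi(u)=\E\Big[\Big(\frac{\nabla\varphi}{\varphi},\frac{D^2\varphi}{\varphi}\Big)(\ell)\ \Big|\ u\Big].\]
Here $\Pp$ is a probability measure, and conditioning on $u$ means conditioning on $K(u)$. Along a random path, $\Xi$ is a bounded martingale. A node $u$ of level $i\in[\sqrt m,m-\sqrt m]$ is \emph{good} if:
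\begin{itemize}
\item[(G1)] $\E[(\partial_e^2\varphi/\varphi)(\ell)\mid u]\le-b/2$ for some unit vector $e$;
\item[(G2)] $\Pp(|\ell|>m^2\mid u)\le\Delta/2$;
\item[(G3)] $\Pp(|\Xi(w)-\Xi(u)|>c^2\mid u)\le c^2$, where $w$ is the random descendant $k_0$ levels below $u$;
\item[(G4)] $\Pp(Z\mid u)<1-\Delta$ for every thin set $Z$ of $u$.
\end{itemize}
A node $u$ of level $m$ is \emph{marked} by the ridge if $|\ell(z_u)|\le2m^2$ and all but at most $\beta m$ of its ancestors are good.

\begin{lem}\label{lem:marked}
The nodes marked by one ridge have $\mu$-measure at least $\rho^{l+2\ve}$.
\end{lem}
\begin{proof}
Since $\mu\ge\rho^{l+\ve}\Pp$, it suffices to bound their $\Pp$-measure below by a positive constant.

Take $e$ from the definition of a ridge. The martingale in (G1) is bounded by a constant $C$ and starts at a value at most $-b$. By optional stopping, it stays below $-b/2$ up to level $m$ with probability at least $b/(2C)$. We show that all other requirements hold with probability $1-o(1)$.

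We have $\Pp(|\ell|>m^2)\le e^{-m^2}\rho^{-l-\ve}$. So with probability $1-o(1)$ the level $m$ node satisfies $|\ell(z_u)|\le2m^2$ and, by the maximal inequality, (G2) holds along the whole path.

Orthogonality of martingale increments gives $\sum_i\E|\Xi_{i+k_0}-\Xi_i|^2=O(k_0)$. Hence the expected number of ancestors violating (G3) is $O(k_0c^{-6})$. With probability $1-o(1)$ there are fewer than $\beta m/4$.

For each node $u$ violating (G4), choose a thin set $Z_u$ that witnesses this. Say that the path \emph{enters} at $u$ if its next node meets $Z_u$, and \emph{exits} otherwise. An exit has conditional probability at most $\Delta$. So $\beta m/4$ exits occur with probability at most $2^m\Delta^{\beta m/4}=o(1)$.

In a node of level $i\in[\sqrt m,m-\sqrt m]$, Taylor's formula puts the set $\{|\ell|\le m^2\}$ inside a tube as in (T2). Use (T3) at the entries and (T2) at the other levels, and sum over the possible sets of entry levels. The points with $|\ell|\le m^2$ and at least $\beta m/4$ entries have $\mu$-measure at most
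\[2^m\Delta^{(l-\ve)(m-O(\sqrt m))+\kappa_0\beta m/4}.\]
This is $o(\rho^{l+\ve})$, because $\ve$ is much smaller than $\kappa_0\beta$. So their $\Pp$-measure is $o(1)$.
\end{proof}

\subsection{Comparison of Two Ridges}

Consider two ridges of the same scale $\rho$, possibly for different parameters, with functions $\ell$ and $\ell'$. Let $u$ be good for the first and $u'$ good for the second, of the same level $i$ and the same type. By (T4), the map $z=f_u(y)\mapsto z'=f_{u'}(y)$ identifies the two subtrees and their measures. Fix $z_0\in K(u)$ with $|\ell(z_0)|\le2m^2$, and put $X=\Delta^{-i}\tau\ld(z_0)(z-z_0)$.

\begin{lem}\label{lem:compare}
There is a unit vector $Y\in\R^l$, depending only on $\ell$ and $u$, with the following property. Suppose that
\[\ell'(z')-\ell(z)=p(X)+O(c^2)\quad\text{on }K(u)\cap\supp\mu,\]
where $p:\F^n\to\R^l$ is a real polynomial map of degree at most two with coefficients $O(c)$. If $c$ is small, then the nonconstant coefficients of $Y\cdot p|_U$ are $O(c^2)$.
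\end{lem}
\begin{proof}
Take $e$ from (G1) for $u$. For a node $w$ and $y\in\R^l$ put
\[F_w(y)=\partial_e\log\int_{K(w)}\varphi(\ell+y)\,d\mu.\]
Define $F'_{w'}$ from $\ell'$ in the same way, with the same $e$. These functions are uniformly bounded in $C^2$, and $F_w(0)$ and $\nabla F_w(0)$ are fixed polynomials in $\Xi(w)$. The vector $Y_0=\nabla F_u(0)$ satisfies
\[Y_0\cdot e=\E[(\partial_e^2\varphi/\varphi)(\ell)\mid u]-\E[(\partial_e\varphi/\varphi)(\ell)\mid u]^2\le-b/2.\]
Put $Y=Y_0/|Y_0|$.

Since $|\ell'-\ell|\le1$, the measures $\Pp(\cdot\mid u)$ and $\Pp'(\cdot\mid u')$ are comparable up to an absolute constant. Let $w,w'$ be corresponding descendants $k_0$ levels below. By (G3), outside a set of $\Pp(\cdot\mid u)$-measure $O(c^2)$ we have
\[\Xi(w)=\Xi(u)+O(c^2),\qquad\Xi'(w')=\Xi'(u')+O(c^2).\]
On $K(w)$ the variable $X$ oscillates by $O(c)$, so $\ell'-\ell$ oscillates by $O(c^2)$. Therefore, at any point of $K(w)\cap\supp\mu$,
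\[F'_{w'}(0)=F_w(p(X))+O(c^2)=F_w(0)+\nabla F_w(0)\cdot p(X)+O(c^2).\]
It follows that
\[Y_0\cdot p(X)=F'_{u'}(0)-F_u(0)+O(c^2)\]
outside a set of conditional probability $O(c^2)$.

If $|\ell(z)|\le m^2$, then $|BX|=O(m^2\Delta^{m-i}+\Delta^i)=o(1)$. Using (G2), we conclude that with conditional probability at least $1-\Delta$, the point $X$ is $o(1)$-close to a point of $U$ at which $Y\cdot p$ is within $O(c^2)$ of a fixed constant. Suppose that the nonconstant part of $Y\cdot p|_U$ had norm greater than a large multiple of $c^2\Delta^{-2}$. After normalizing it, this event would lie in a thin set, contrary to (G4).
\end{proof}

\subsection{Counting Marked Nodes}\label{sec:count}

Define an exponent $\kappa$ as follows. For affine sets, $\kappa=0$. For nonlinear sets, $\kappa>0$ is an exponent valid for all $K_j$ in Lemma \ref{lem:spread}. Under the hypotheses of Theorem B(b), we take instead a number $\kappa\in(l,\sum d_j^*)$. The exponent is chosen before $\ve$ and $\Delta$. Let $\mathcal M(\tau,\rho)$ be the union of the nodes marked by the ridges of $\nu_\tau$ at scale $\rho$.

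\begin{prop}\label{prop:count}
For small $\rho$,
\[\int_{T_0}\mu(\mathcal M(\tau,\rho))\,d\tau\le\rho^{\dim T-l+\kappa-O(\beta)}.\]
\end{prop}
\begin{proof}
Consider the triples $(\tau,t,u)$ such that $u$ is marked by the ridge $(t,\rho)$ of $\nu_\tau$. To each we associate
\[\sigma=\tau\ld(z_u)f_u'(o)/\rho,\]
which lies in a compact subset of $\G$ independent of $\rho$. The \emph{label} of a triple consists of:
\begin{itemize}
\item the set of levels at which the ancestor of $u$ is good;
\item the types of the ancestors at the levels $m-2^s$, $s=0,1,2,\dots$;
\item the cube of a grid of side $c$ that contains $\ell(z_u)$.
\end{itemize}
There are at most $2^mm^{O(\log m)}\le\rho^{-O(\ve)}$ labels. Fix one.

For $0\le k\le m$, two triples are in the same \emph{$k$-class} if their nodes have the same last $2k+k_0$ edges and their elements $\sigma$ lie in the same dyadic cube of side $\approx c\Delta^k$, in logarithmic coordinates. If there are fewer than $2k+k_0$ edges, we require all of them to agree. The number of $0$-classes is bounded independently of $\rho$. By (T1) there are at most $\Delta^{-d-O(\ve)}$ possible edges. So a $k$-class always splits into at most $\Delta^{-O(1)}$ classes of order $k+1$.

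We improve this bound when the level $m-k$ is good and $|k-m/2|>\sqrt m$. Fix a triple $(\tau,t,u)$ in the class, and let $(\tau',t',u')$ be any other. Their ancestors at level $m-k$ have the same type, by (T4), because some $2^s$ lies in $[k,2k]$. Let $z,z'$ be corresponding points of these ancestors, and put
\[x=\frac{\tau\ld(z_u)(z-z_u)}{\rho},\qquad\xi=\frac{\sigma'}{\sigma}-1,\qquad\gamma=\frac{\NN_{u'}(o)-\NN_u(o)}{\sigma}.\]
Then $x=O(\Delta^{-k})$ and $\xi=O(c\Delta^k)$.

\emph{Case 1: $k<m/2-\sqrt m$.} Write $u=u^-w$ and $u'=u'^-w$, where $w$ consists of the last $2k+k_0$ edges. Then $|f_w'(o)|\approx c\Delta^{2k}$, so $\gamma=O(c\Delta^{2k})$ by (\ref{eq:chain}). We have $z=f_{u^-}(y)$ and $z'=f_{u'^-}(y)$ for a common point $y$, and $\zeta=(y-f_wo)/f_w'(o)$ is $O(\Delta^{-k})$. Since $k\ge\sqrt m$, equations (\ref{eq:chain}) and (\ref{eq:taylor}) give
\[x=\sigma\big(\zeta+\tfrac12(\NN_u(o)-\NN_w(o))\zeta^2\big)+o(1).\]
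Taylor's formula for $h_\tau$ gives $\ell(z)=\ell(z_u)+Bx+O(\Delta^{m-2k})$. The same formulas hold for the second triple. Subtracting,
\begin{equation}\label{eq:diff}
\ell'(z')-\ell(z)=\ell'(z_{u'})-\ell(z_u)+B(\xi x+\tfrac12\gamma x^2)+o(1).
\end{equation}
In the variable $X\approx\Delta^kx$, this polynomial has coefficients $O(c)$. Lemma \ref{lem:compare} gives a unit vector $Y$, depending only on the first triple, such that for all $x\in U$
\begin{equation}\label{eq:constraints}
|Y\cdot B(\xi x)|=O(c^2\Delta^k|x|),\qquad|Y\cdot B(\gamma x^2)|=O(c^2\Delta^{2k}|x|^2).
\end{equation}
We now fix $c$ so small that the terms $O(c^2)$ here are at most $c\Delta^{10}$. By Lemma \ref{lem:lin}(a), the point $\log(\sigma'/\sigma)$ lies within $O(c\Delta^{k+10})$ of a fixed subspace of dimension $l$, with a constant depending only on $B$. Hence $\sigma'$ can lie in at most $\Delta^{-l-\ve}$ of the next cubes.

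Let $v$ be the concatenation of the two edges of $u'$ that precede $w$. By (\ref{eq:chain}),
\[\NN_{u'}(o)=\NN_w(o)+f_w'(o)\big(\NN_v(f_wo)+\text{an error of size at most }\Delta^{2-O(\ve)}\big).\]
The coordinates of $f_w'(o)/\sigma$ have equal moduli up to factors $\Delta^{\pm O(\ve)}$. Apply the second estimate in (\ref{eq:constraints}) and Lemma \ref{lem:lin}(b). There is $j$ such that, once the other components of $v$ are chosen, $\NN_{v_j}(f_{w_j}o_j)$ lies within $\Delta^{2-O(\ve)}$ of a fixed hyperplane. Under the hypotheses of Theorem B(b), Lemma \ref{lem:lin}(c) puts every $\NN_{v_j}(f_{w_j}o_j)$ within that distance of a fixed point. In either case (\ref{eq:words}), with $r=\Delta^2$, leaves at most
\[\Delta^{-2(d-\kappa)-O(\ve)}\]
choices for the two new edges. For affine sets this is the trivial bound.

\emph{Case 2: $k>m/2+\sqrt m$.} Now $u=u'$ and there are no new edges. For Theorem B, the element $\sigma'$ ranges in a coset of $T$, which has dimension $l$. For Theorem A, equation (\ref{eq:diff}) holds exactly with $\gamma=0$, and we argue as before. In both settings there are at most $\Delta^{-l-\ve}$ next cubes.

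All but $\beta m+O(\sqrt m)$ values of $k$ fall under one of the two cases. So there are at most $\rho^{-l-(d-\kappa)-O(\beta)}$ classes of order $m$, over all labels. Each determines a node $u$, with $\mu(K(u))=O(\rho^{d-\ve})$, and confines $\tau$ to a set of measure $O(\rho^{\dim T})$. The proposition follows.
\end{proof}

\subsection{Proof of the Theorems}

\begin{proof}[Proof of Theorem A]
Assume first that the $K_j$ are nonlinear, or affine with (D). These hypotheses are unchanged when $K$ is replaced by $\ld K$, so it suffices to treat almost every $\tau\in T_0$. Let $\mathcal E_\rho$ be the set of $\tau\in T_0$ for which $\nu_\tau$ has a ridge at scale $\rho$. By Lemma \ref{lem:ridge} and the Borel--Cantelli lemma, it suffices to bound the measure $|\mathcal E_\rho|$ by a positive power of $\rho$. Lemma \ref{lem:marked} and Proposition \ref{prop:count} give
\[|\mathcal E_\rho|\le\rho^{N-2l+\kappa-O(\beta)}.\]
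For small $\ve$ this is enough, unless the sets are affine and $N=2l$.

In that case let $i=\lfloor m/(4N)\rfloor$. Call $\tau$ \emph{separated} if $|B\tau(z_v-z_{v'})|>4m^2\rho$ for all distinct nodes $v,v'$ of level $i$. By Lemma \ref{lem:trans} and $d\le N$, the other parameters have measure
\[O\big(M^{2i}(m^2\rho\Delta^{-i})^l\big)\le\rho^{1/4}.\]

Write a node of level $m$ as $u=vw$, with $v$ of level $i$. Its \emph{record} consists of the type of $v$, the constant $f_v'$, and the last $m-i$ edges. There are finitely many branches and $v$ has length $O(m)$, so $f_v'$ takes polynomially many values. Hence there are at most $\rho^{-\ve}M^{m-i}$ records.

Fix a record, and repeat the count of Proposition \ref{prop:count} for $k\le m-i$, among triples with this record. The ancestors at level $m-k$ have the same type, we have $\sigma'/\sigma=\tau'/\tau$, and (\ref{eq:diff}) holds exactly with $\gamma=0$. So each good step allows at most $\Delta^{-l-\ve}$ cubes. The parameters with a marked node having this record therefore have measure at most
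\[\Delta^{(N-l)(m-i)}\rho^{-O(\beta)}=\Delta^{l(m-i)}\rho^{-O(\beta)}.\]

Two nodes $vw$ and $v'w$ with the same record satisfy $z_{vw}-z_{v'w}=z_v-z_{v'}$. If $\tau$ is separated, the nodes marked by one ridge thus have distinct records. By Lemma \ref{lem:marked} there are at least $\rho^{l+2\ve}M^{m-i_0}$ of them. Counting pairs of a parameter and a record, the separated part of $\mathcal E_\rho$ has measure at most
\[\rho^{-l-O(\beta)}M^{-i}\Delta^{l(m-i)}\le\rho^{(d-l)/(4N)-O(\beta)}.\]
This is again a positive power of $\rho$.

Finally, let the sets be affine and $N=2$. There are $\approx r^{-d_j}$ loops of size $\approx r$, and their derivatives take a number of values polynomial in $\log(1/r)$. The loops with the most frequent derivative have disjoint cylinders. They generate a subset of $K_j$ whose dimension tends to $d_j$ as $r\to0$. So we may assume that all branches of $K_j$ have the same derivative. If (D) holds, we are done. If it fails, then suitable powers of these derivatives equal one positive number. After iterating, the last part of Theorem C applies. The argument above then shows that the exceptional parameters in any compact set have measure $O(\ve)$. Let $\ve\to0$.
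\end{proof}

\begin{proof}[Proof of Theorem B]
Put $\nu=h_*\mu$. Let $A_\rho$ be the set of $t$ such that $(\tau t,\rho)$ is a ridge of $\nu_\tau$ for all $\tau\in T_0$. Let $J_\rho$ be the cardinality of a maximal $10m^2\rho$-separated subset of $A_\rho$. For each $\tau$, the ridges given by this subset mark disjoint families of nodes. Lemma \ref{lem:marked} and Proposition \ref{prop:count}, with $\dim T=l$, give
\begin{equation}\label{eq:J}
J_\rho\le\rho^{\kappa-l-O(\beta)}.
\end{equation}
In case (b) we have $\kappa>l$, so $A_\rho$ is empty for all small $\rho$. By Lemma \ref{lem:ridge}, the set $\supp\nu\subset h(K)$ has nonempty interior.

For (a), property (T2) gives $\nu(V_r(t))=O(r^{l-\ve})$, and hence $g_r=O(r^{l-\ve})$. The integral of $g_r$ is a constant times $r^l$, and most of it comes from a fixed ball. So for a small constant $c_1$, the set $H_r=\{g_r\ge c_1r^l\}$ has measure at least a constant times $r^\ve$.

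Let $t_0\in H_r\setminus\supp\nu$. The maximum in Lemma \ref{lem:ridge} is at least $c_1r^{-\ve}$, and it is $O(\rho_0^{-2\ve})$. Thus $\rho_0=O(r^{1/2})$, and $t_0\in V_{2R\rho}(A_\rho)$ for some $\rho=O(r^{1/2})$. By (\ref{eq:J}), this neighborhood has measure at most $\rho^{\kappa-O(\beta)}$. Summing over $\rho$ gives $|H_r\setminus\supp\nu|\le r^{\kappa/3}$. For $\ve<\kappa/3$ and small $r$ this is less than $|H_r|$. Hence $\supp\nu$ has positive measure.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:ss} and \ref{cor:cf}]
A self-similar set in $\R$ or $\C$ contains affine Cantor sets of almost the same dimension, as in \cite{PS}. To see this, take a maximal disjoint family among the images of size $\approx r$ of an invariant ball. Keep those with the most frequent linear part, and compose them in pairs to remove reflections. Now apply Theorem A(ii) with $Bx=x_1\pm x_2$ or $Bz=\re z$.

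For continued fractions, using the second iterate in the real case, a branch has the form $(p_k+xp_{k-1})/(q_k+xq_{k-1})$. Thus
\[\NN_\theta(x)=\frac{-2}{x+y_\theta},\]
where $y_\theta$ is the continued fraction whose digits are those of the past, read from the most recent one. Reversing a word preserves $q_k$, so the law of $y_\theta$ gives mass $O(r^{d_j})$ to balls of radius $r$. Hence $K_j$ is not essentially affine and $d_j^*\ge d_j$. Apply Theorem B(b).
\end{proof}

The following example is in the spirit of \cite{NPS,Rap}.

\begin{exm}\label{ex:lattice}
Let $\omega=100+i$, and let $E$ be the set of sums $\sum_{k\ge1}s_k\omega^{-k}$ with $s_k\in\{0,\dots,10\}+i\{0,\dots,10\}$. This is an affine Cantor set of dimension $\log121/\log|\omega|>1$. It satisfies (D), since $\omega/|\omega|$ is not a root of unity. We have $E\subset V_{0.15}(0)$ and $\omega^kE\subset\Z[i]+E$. So if a unit complex number $\ld$ is close enough to $(\omega/|\omega|)^k$, then $\re(\ld E)$ lies in the $|\omega|^{-k}/5$-neighborhood of $|\omega|^{-k}\Z$. For a residual set of $\ld$ this happens for infinitely many $k$. Then $\re(\ld E)$ has no density points and is a null set.
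\end{exm}

\section{Proof of the Tree Lemma}

\subsection{Prescribing the Derivative}

\begin{lem}\label{lem:steer}
Suppose that the $K_j$ are all nonlinear, or all affine and satisfy (D). For each $\eta>0$ there is $C_0\ge1$ with the following property. For every $\omega\in\G$ with $|\omega|\le1/C_0$, there are a tuple of loops $v$ and a number $s\in[1/C_0,1]$ such that
\[f_v(K(a))\subset V_\eta(o),\qquad\dist(f_v'(o),s\omega)<\eta.\]
\end{lem}
\begin{proof}
Work first with one set $K_j$, and drop the index from words and points. Let $\G_j$ be the $j$-th factor of $\G$. In the compact group $\G_j/\alpha^\Z$, let $H_j$ be the set of limits of $f_v'(o)$ along sequences of loops whose cylinders shrink to $o$. It is closed, and it is a semigroup by (\ref{eq:taylor}). Hence it is a subgroup.

We claim that $H_j$ is the whole group if $K_j$ is nonlinear. Otherwise some nontrivial character $\chi$ is trivial on $H_j$. Write $\chi(e^z)=\exp(i\re(c_\chi z))$, with $0\neq c_\chi\in\F$. Let $\theta=\dots\pi\pi$ and $k'=\lim_{R\to\infty}\alpha^{-R}f_{\pi^R}'$. For every loop $w$, the class of $\Gamma(w):=k'(f_wo)f_w'(o)$ belongs to $H_j$. For a loop $u$, the function
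\[\psi_u(x)=k'(f_ux)f_u'(x)/k'(x)\]
satisfies $\psi_u(f_wo)=\Gamma(uw)/\Gamma(w)$. The points $f_wo$ are dense in $K_j(a)$, so $\chi\circ\psi_u=1$ there. Differentiating along $K_j$ by (\ref{eq:taylor}) gives
\[\re\big(c_\chi(\NN_{\theta u}(x)-\NN_\theta(x))\,y\big)=0\]
for every tangent direction $y$ of $K_j$ at $x$. These directions span $\F$ over $\R$, so $\NN_{\theta u}=\NN_\theta$. The pasts $\theta u$ are dense among those ending in $a$, so all such pasts have the same $\NN$. By (\ref{eq:chain}) and mixing, the same is true for every last letter. Thus $K_j$ is essentially affine, a contradiction.

Under either hypothesis, the elements of $\prod H_j$ divided by scalars $s\in(0,1]$ are therefore dense in the compact group $\G/\prod\alpha_j^\Z$. Here we use that a closed subsemigroup of a compact group is a group. Choose finitely many pairs $(v,s)$, with $f_v(K(a))\subset V_\eta(o)$, such that the elements $f_v'(o)/s$ are $\eta$-dense. Given $\omega$, one of these pairs and some $R\in\Z^n$ satisfy $\dist(f_v'(o)\alpha^R,s\omega)<\eta$. If $\omega$ is small, all $R_j$ are nonnegative, and $v\pi^R$ is the required tuple.
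\end{proof}

\subsection{Proof of Lemma \ref{lem:spread}}\label{sec:spread}

We first show that, for each $x$, the set of values $\NN_\theta(x)$ lies in no hyperplane. Choose pasts $\theta,\theta'$ and a word $w_0$ ending in $a$, such that $\psi=\NN_\theta-\NN_{\theta'}$ is nonzero and has almost constant argument on $K_j(w_0)$. For a word $w$ starting with $w_0$,
\[\NN_{\theta w}(x)-\NN_{\theta'w}(x)=\psi(f_wx)f_w'(x)\ne0.\]
This suffices if $\F=\R$. If $\F=\C$, take $w=w_0v\pi^Rw_1$, where $w_1$ connects $a$ to the letter of $x$ and $R$ is large. By Lemma \ref{lem:steer} for $n=1$, we can choose $v$ so that the argument of this difference is close to any given value.

By compactness there is $c_1>0$ such that, for all $x$ and $L$, some past has $\dist(\NN_\theta(x),L)\ge c_1$. By (\ref{eq:chain}) there are then $R_1,c_2>0$ with the following property. For all $x$, $L$ and $w$, some word $v$ of length $R_1$ satisfies
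\[\dist(\NN_{\theta vw}(x),L)\ge c_2r_w\quad\text{for all }\theta.\]
Given that a past ends in $w$, it ends in $vw$ with probability at least a constant $p>0$. Reveal the past in blocks of $R_1$ letters, starting from the most recent. For a number of blocks $k\approx\log(1/r)$ we still have $c_2r_w>r$. So the set in (\ref{eq:frost}) has measure $O((1-p)^k)$. \qed

\subsection{Good Blocks}

Fix a compact neighborhood $\Lambda_1$ of $1\in\G$, with normalized Haar measure. We choose a small $\delta$ in terms of $\ve$, then an integer $q$, and finally a large integer $L$. In the rest of the paper, $C$ and the constants in $O(\cdot)$ and $\approx$ do not depend on these choices. Exponents $O(\ve)$ are converted to $\ve$ at the end by starting with a smaller $\ve$.

Choose $R$ with $K(\pi^R)\subset V_\delta(o)$. Let $\Phi(x)=(x-o)/\alpha^R$ and $K^0=\Phi(K(\pi^R))$, and let $\mu_0$ be the normalized product of the natural measures on $K^0$. Take nested partitions $\mathcal P_k$ of $K^0$ into products of cylinders of diameter $\approx\delta^k$, with $\mathcal P_0=\{K^0\}$. Their atoms have mass $\approx\delta^{kd}$.

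For $P\in\mathcal P_{k+1}$, fix $x_P\in P$ and let $P^+\in\mathcal P_k$ be its parent. Let $A$ be a large constant. For $e\in U$, either zero or a unit vector, let $W_e(\ld,P)$ be the relative measure in $P^+$ of the points $x$ with
\[|B\ld(x-x_P)|\le A\delta^{k+1},\qquad|e\cdot\ld(x-x_P)|\le A\delta^{k+1}.\]
We claim that, for some $\kappa_1>0$ depending only on $K$ and $l$,
\begin{equation}\label{eq:W}
\int_{\Lambda_1}W_0\,d\ld\le C\delta^l,\qquad\int_{\Lambda_1}W_e\,d\ld\le C\delta^{l+2\kappa_1}\quad(|e|=1).
\end{equation}

Put $y=\delta^{-k}(x-x_P)$. For $l<d'<d$, the average of $|y|^{-d'}$ over $P^+$ is bounded. So the first estimate follows from Lemma \ref{lem:trans}. For the second, suppose first that all $|y_j|\ge\delta^{1/(2N)}$. Then $\ld y$ has density $O(\delta^{-1/2})$ on a bounded set, and the two inequalities cut out a volume $O(\delta^{l+1})$. These points contribute $O(\delta^{l+1/2})$. The remaining points have relative measure $O(\delta^{\min_jd_j/(2N)})$. By Lemma \ref{lem:trans} and H\"older's inequality, they contribute $\delta^l$ times a positive power of $\delta$. This proves (\ref{eq:W}).

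Call $P$ \emph{$0$-heavy} for $\ld$ if $W_0>\delta^{l-\ve}$. For a unit vector $e$, call it \emph{$e$-heavy} if $W_e>\delta^{l+\kappa_1}$. If $\delta$ is small, each of these events has probability at most $\ve^2$ in $\ld$.

Let $\mathcal D$ consist of $0$ and a $\delta$-net of the unit sphere of $U$. Fix $\ld^1,\dots,\ld^q\in\Lambda_1$. A \emph{block} is a sequence $(P^1,\dots,P^q)\in\mathcal P_L^q$. It is \emph{good} if, for every $e\in\mathcal D$, the ancestor of $P^s$ in $\mathcal P_k$ is $e$-heavy for $\ld^s$ for at most $\ve qL$ of the pairs $(s,k)$ with $1\le s\le q$ and $1\le k\le L$.

Choose the $\ld^s$ and $P^s$ independently at random. For each $e$, the proportion of $e$-heavy pairs is the mean of $q$ independent variables in $[0,1]$, each with expectation at most $\ve^2$. By Chebyshev's inequality there is $q$, independent of $L$, for which the block is good with probability at least $1/2$. We can therefore fix $\ld^1,\dots,\ld^q$ so that the set $\mathcal W$ of good blocks has $\mu_0^q$-measure at least $1/2$.

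\subsection{Proof of Theorem C}

Let $C_0$ be given by Lemma \ref{lem:steer} for $\eta=\delta$, and let $\Lambda=V_\delta(1)$. Take $C_1\ge C_0$ large in terms of $C_0$ and $R$, but independent of $L$. Put
\[\Theta=\delta^L/C_1,\qquad\Gamma=\Theta^q,\qquad\Delta=\Gamma^3.\]
For large $L$, all constants independent of $L$ are less than $\Gamma^{-\ve}$, and $\Delta<\Delta_0$. A tuple $u$ ending in $a$ is \emph{adapted to $r$} if every $|f_{u_j}'(o_j)|/r$ lies in $[C_1/(CC_0),CC_1]$, for a suitable constant $C$. By Lemma \ref{lem:steer}, every cylinder contains tuples adapted to any sufficiently small $r$. This provides the root.

\emph{One stage.} Let $u$ be adapted to $r$. Since $C_1$ is large, Lemma \ref{lem:steer} and (\ref{eq:taylor}) give $v$ and $s\in[1/C_0,1]$ with
\[f_{uv}'(o)\,\alpha^R=sr\ld^1(1+O(\delta)).\]
Then $F=f_{uv}\circ\Phi^{-1}$ satisfies
\begin{equation}\label{eq:embed}
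\ld\big(F(y)-F(x)\big)=sr\big(\ld^1(y-x)+O(\delta|y-x|)\big)
\end{equation}
for $x,y\in K^0$ and $\ld\in\Lambda$. Given $P^1\in\mathcal P_L$, append to $uv$ the words of the cylinder $\Phi^{-1}P^1$, followed by words of bounded length that return to $a$. The result is adapted to $\Theta r$. Repeat this with $\ld^2,P^2$, and so on. Each block in $\mathcal W$ produces an extension of $u$ adapted to $\Gamma r$, and these extensions have disjoint cylinders. We call this a \emph{stage}.

Let $Z=\{|B\ld z-t|\le\Gamma r\}$ with $\ld\in\Lambda$. Consider any of the $q$ steps, the previous ones being fixed. Suppose that the images of two atoms $P,P'\in\mathcal P_{k+1}$ with the same parent both meet $Z$. By (\ref{eq:embed}) and $C_1\ge C_0$, the atom $P'$ lies in the set that defines $W_0(\ld^s,P)$, provided $A$ is large. So the children of a given parent that meet $Z$ and are not $0$-heavy have relative measure at most $\delta^{l-\ve}$. Summing over the positions of the heavy pairs, the good blocks that meet $Z$ have measure at most
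\[2^{qL}\delta^{(l-\ve)(1-\ve)qL}\le\Gamma^{l-O(\ve)}.\]

Now intersect $Z$ with a slab $\{|e_0\cdot\ld z-t'|\le\Gamma r\}$, where $e_0\in U$ is a unit vector. The same argument, with $e\in\mathcal D$ within $\delta$ of $e_0$, gives the bound $\Gamma^{l+\kappa_1-O(\ve)}$.

All blocks have the same measure $\delta^{qLd}$ up to a factor $C^q$. So both bounds hold for proportions of $\mathcal W$, and $\#\mathcal W\ge\Gamma^{-d+O(\ve)}$. By covering, the bounds persist when the widths are multiplied by $\Gamma^{-O(\ve)}$.

\emph{Edges.} An edge consists of three consecutive stages, so $M=(\#\mathcal W)^3$. The bound for $M$ and properties (T1) and (T2) follow at once.

For (T3), use the coordinates $X=\Delta^{-i}\ld(z-z_0)$. The node has diameter at most $\Gamma^{-\ve}$, and the pieces obtained after two stages have diameter at most $\Gamma^{2-\ve}$. A thin set lies in a tube of width $O(\Delta^2)$. Split the relevant part of $\{x\in U:|p(x)|\le\Delta^2\}$ according to whether $|\nabla p(x)|\le\Gamma$.

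The part where $|\nabla p|\le\Gamma$ is empty if $\|D^2p\|\le\Gamma^\ve/8$. Otherwise it lies in a slab of width $\Gamma^{1-O(\ve)}$, and we use the slab bound in the first stage.

For the other part, take two of its points $x,x_1$ near the same piece of the second stage. Taylor's formula gives
\[|\nabla p(x_1)\cdot(x-x_1)|\le\Gamma^{4-O(\ve)}.\]
So near this piece the set lies in a slab of width $\Gamma^{3-O(\ve)}$, and we use the slab bound in the third stage.

In both cases we use the tube bound in the other two stages. The proportion of children that meet the thin set is at most $\Gamma^{3l+\kappa_1-O(\ve)}$. This gives (T3) with $\kappa_0=\kappa_1/4$.

\emph{Types.} So far the steering words depend on the whole node. We modify the construction to obtain (T4). Call two tuples $u,u'$ adapted to $\Delta^i$ \emph{close} if
\[\dist(f_{uw}'(o),f_{u'w}'(o))\le\delta i^{-2}\quad\text{for all tuples of loops }w.\]
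By (\ref{eq:taylor}), this holds if $f_u'(o)$ and $f_{u'}'(o)$ agree up to a small multiple of $\delta i^{-2}$ and the two tuples share a suffix of that size. So the tuples adapted to $\Delta^i$ split into polynomially many classes of mutually close elements. Choose a representative of each class.

The type of the root is the root itself. If a node $u$ has type $u^*$, give it the edges constructed above for $u^*$, and let the type of $ue$ be the representative of the class of $u^*e$. Then (T4) holds. By induction,
\[\dist(f_{uw}'(o),f_{u^*w}'(o))\le\delta\sum_{i\ge1}i^{-2}\le2\delta\]
for every node $u$ and every $w$. Hence (\ref{eq:embed}) remains true for the actual nodes, and so do (T1)--(T3).

\emph{The case of a common ratio.} Here $U$ is a line, so $\mathcal D=\{0,\pm e\}$. Take $q=1$, and let $\delta$ be a power of the common ratio. The expected proportion of $e$-heavy levels is at most $\ve^2$. By Markov's inequality, the good blocks have measure at least $1/2$ for all $\ld^1\in\Lambda_1$ outside a set of measure $O(\ve)$. Replace $K$ by $\ld^1K$, so that $\ld^1=1$.

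Words of equal length have the same positive derivative in all coordinates. We can therefore omit the steering words, and let $\Theta\approx\delta^L$ be the common contraction of the blocks. Then (\ref{eq:embed}) holds, there is one type at each level, and the rest of the proof is unchanged. \qed

\end{document}
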